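\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{qtn}{Question}
\newtheorem*{rem}{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Hy}{\mathbf H_{\mathbb C}}
\newcommand{\Gam}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
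\DeclareMathOperator{\real}{Re}

\begin{document}

\title{Fixed points on CAT(0) spaces and lattices in $\SU(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a congruence arithmetic lattice of second type in $\SU(n,1)$ fixes a point whenever it acts by isometries on a complete CAT(0) space of dimension at most $2n-14$. This is optimal up to the additive constant. Every subgroup of index $N$, congruence or not, has the same property in dimensions up to $2n-C\log(2N)$, where $C$ is an absolute constant. We also show that for every odd prime $n+1$ the congruence lattices fix a point on every complete $\R$-tree. For $n=2$ this contains Stover's theorem that they have Property (FA).
\end{abstract}

\section{Introduction}\label{intro}

How large must a nonpositively curved space be for a given lattice to act on it without a fixed point? Serre's Property (FA) says that a tree is too small. Farb \cite{Fa} introduced Property $(\mathrm{FA}_k)$, which says the same of $k$-dimensional CAT(0) cell complexes. Bader, Bader, Bader and Sauer \cite{BBBS} recently proved $(\mathrm{FA}_{r-1})$ for irreducible lattices in semisimple groups of rank $r$ with Property (T). In rank one, Fr\k{a}czyk and Lowe \cite{FL} proved $(\mathrm{FA}_2)$ for cocompact lattices in $F_{4(-20)}$.

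Lattices in $\SU(n,1)$ never have Property (T), and here the answer depends on the arithmetic. Lattices defined by Hermitian forms over fields have congruence subgroups that map onto $\Z$, by work going back to Kazhdan \cite{Ka}. At the other extreme are the lattices of \emph{second type}, defined by division algebras of degree $n+1$. The main theorem of Stover \cite{St} is that congruence lattices of second type in $\SU(2,1)$ have Property (FA). For $n+1$ prime, Klingler \cite{Kli} proved that the corresponding ball quotients have no symmetric differentials of degree less than $n$, and deduced rigidity of their low-dimensional linear representations.

These results depend on the Siu--Sampson theorem that harmonic maps from compact K\"ahler manifolds to suitable targets are pluriharmonic. It applies to trees, buildings and certain other complexes \cite{GS,Su,DM}, but it needs more than nonpositive sectional curvature even when the target is smooth. Our main result has no hypothesis on the target other than its dimension. Throughout, $\dim Y$ is the supremum of the topological dimensions of the compact subsets of $Y$.

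\begin{thm}\label{main}
Let $\Gam<\SU(n,1)$, $n\geq2$, be a congruence arithmetic lattice of second type, and let $\beta$ be the largest proper divisor of $n+1$. Every isometric action of $\Gam$ on a complete CAT(0) space $Y$ with
\begin{equation}\label{bound}
\dim Y<2n-\frac{8n(n+1)}{n^2-\beta^2}
\end{equation}
has a global fixed point. In particular, this holds if $\dim Y\leq 2n-14$. If $n+1\geq 11$ is prime, it holds for $\dim Y\leq 2n-9$.
\end{thm}

The space need not be polyhedral or locally compact, and the action need not be semisimple. Thus for $n\geq8$ the lattice has Property $(\mathrm{FA}_{2n-14})$, and it fixes a point on every Hadamard manifold of dimension at most $2n-14$ on which it acts. Since $\Gam$ has no fixed point on $\Hy^n$, the least dimension of an action without fixed point lies between $2n-13$ and $2n$. We have not been able to close this gap.

\begin{qtn}
Does a congruence lattice of second type in $\SU(n,1)$ fix a point on every complete CAT(0) space of dimension less than $2n$ on which it acts by isometries?
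\end{qtn}

The congruence hypothesis can be dropped at a cost that is logarithmic in the index.

\begin{thm}\label{noncong}
There is an absolute constant $C$ with the following property. If $\Gam$ is as in Theorem \ref{main} and $\Lambda<\Gam$ is any subgroup of finite index $N$, then every isometric action of $\Lambda$ on a complete CAT(0) space of dimension at most $2n-C\log(2N)$ has a global fixed point.
\end{thm}

\begin{cor}\label{fa}
There is a constant $c>1$ such that, for all large $n$, every subgroup of index at most $c^n$ in a congruence lattice of second type in $\SU(n,1)$ has Property (FA).
\end{cor}

\begin{proof}
Take $c=e^{1/C}$. Then $2n-C\log(2N)\geq n-C\log 2\geq1$ for large $n$, and a simplicial tree is a complete CAT(0) space of dimension at most one.
\end{proof}

Both theorems come from a spectral criterion that involves no arithmetic. For a compact complex hyperbolic manifold $X$, let $\lam(X)$ be the smallest eigenvalue of the rough Laplacian $\nabla^*\nabla$ on trace-free symmetric $2$-tensors. The metric is normalized to have holomorphic sectional curvature $-4$.

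\begin{thm}\label{criterion}
Let $X$ be a compact complex hyperbolic manifold of complex dimension $n$. If $\pi_1(X)$ acts by isometries and without a global fixed point on a complete CAT(0) space of finite dimension $k$, then
\begin{equation}(2n-k)\,\lam(X)\leq 8n(n+1).\end{equation}
\end{thm}

The idea is as follows. Let $A$ be the square root of the metric pulled back by a harmonic map. A Bochner inequality shows that the Rayleigh quotient of $A$ is of order at most $n$. For lattices of second type $\lam(X)$ is of order $n^2$, so $A$ is close to a multiple of the identity and has nearly full rank.

Harmonic maps into limit spaces are a familiar source of fixed point theorems; see \cite{Gr,IN}. Bochner inequalities for the energy density of maps to CAT(0) spaces were proved by Freidin \cite{Fr} and by Zhang, Zhong and Zhu \cite{ZZZ}. We need to control the derivative of the whole tensor $A$, and we do so by comparing distances in the target with energies of slightly bent paths. For $n+1$ prime, spectral estimates of the kind we use are due to Bergeron and Clozel \cite[\S10.3]{BC}. We derive the estimate for all $n$ from Mok's endoscopic classification \cite{Mo}. The statements that were assumed in \cite{Mo} are supplied by the preprints \cite{AGIKMS,HD}.

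The bound (\ref{bound}) says nothing for $n\leq5$ or $n=7$. When $n+1$ is prime, we can still treat one-dimensional targets for every $n$.

\begin{thm}\label{trees}
If $n+1$ is an odd prime, every isometric action of a congruence arithmetic lattice of second type in $\SU(n,1)$ on a complete $\R$-tree has a global fixed point.
\end{thm}

For $n=4$ this follows quickly from \cite{Kli}. For $n=2$ we follow \cite{St} in using the Picard number, but we exclude dihedral actions by a different argument.

\section{Preliminaries}\label{prelims}

\subsection{Complex hyperbolic space}

Put $m=2n$. With our normalization, geodesic spheres in $\Hy^n$ are homogeneous, and the ball of radius $r$ has volume
\begin{equation}\label{volume}
V(r)=\mathrm{const}\cdot\sinh^m r,\qquad\text{so that}\qquad \frac{V(r)}{V'(r)}=\frac{\tanh r}{m}.
\end{equation}
The bottom of the $L^2$ spectrum of the Laplacian on functions is $n^2$. A point stabilizer in $\PU(n,1)$ is $\U(n)$. Each finite-dimensional orthogonal or unitary representation of $\U(n)$ defines a bundle with a metric connection on every complex hyperbolic $n$-manifold $X$.

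When $X$ is compact, integrals over $X$ and over its unit tangent bundle $SX$ are taken with respect to the natural probability measures. Tensors carry the Hilbert--Schmidt norm, and we identify symmetric $2$-tensors with symmetric endomorphisms.

\subsection{Congruence lattices of second type}

Let $F$ be a totally real number field and $E/F$ a totally imaginary quadratic extension. Let $D$ be a central division algebra over $E$ of degree $n+1$, with an involution $\tau$ inducing the nontrivial automorphism of $E/F$. Let $G$ be the $F$-group with
\begin{equation}G(F)=\{x\in D:\tau(x)x=1\}.\end{equation}
We assume that $G$ is $\U(n,1)$ at one real place $v_0$ and compact at the others.

For an open compact subgroup $K<G(\A_f)$, put $\Gam_K=G(F)\cap K$. The reduced norms of elements of $\Gam_K$ are roots of unity. We always take $K$ small enough that $\Gam_K$ is torsion-free and lies in $\SU(n,1)$. Then $X_K=\Gam_K\backslash\Hy^n$ is a connected component of the compact manifold
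\begin{equation}S_K=G(F)\backslash\big(\Hy^n\times G(\A_f)/K\big).\end{equation}
A \emph{congruence arithmetic lattice of second type} is a lattice in $\SU(n,1)$ containing some $\Gam_K$.

\subsection{CAT(0) spaces and harmonic maps}\label{harmonic}

A group with a bounded orbit on a complete CAT(0) space fixes a point \cite[II.2.8]{BH}. So it is always enough to find a point fixed by a subgroup of finite index. Our dimension agrees with Kleiner's geometric dimension \cite[Theorem A]{Kle}. An ultralimit of complete CAT(0) spaces of dimension at most $k$ is again such a space \cite[Lemma 11.1]{Ly}. The spaces of dimension at most one are the complete $\R$-trees.

Let $X=\Gam\backslash\Hy^n$ be a compact manifold, let $\Gam$ act on a complete CAT(0) space $Y$, and let $u:\Hy^n\lra Y$ be equivariant and Lipschitz. By \cite{Ki} and \cite[Theorem 2.3.2]{KS}, there is a bounded measurable nonnegative symmetric tensor $h$ on $X$ such that, at almost every $x$,
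\begin{equation}\label{diff}
d\big(u(\exp_xv),u(\exp_xw)\big)=h_x(v-w,v-w)^{1/2}+o(|v|+|w|).
\end{equation}
At such a point, an ultralimit of dilations of $Y$ based at $u(x)$ contains a Euclidean space of dimension $\rank h_x$. Hence
\begin{equation}\label{rank}
\rank h\leq\dim Y\quad\text{almost everywhere}.
\end{equation}
The energy of $u$ is $\En(u)=\int_X\tr h$. We also put
\begin{equation}I_u(r)=\int_{SX}d^2\big(u(x),u(\exp_xrv)\big).\end{equation}
The geodesic flow preserves the measure on $SX$, so $I_u(r)\leq r^2\En(u)/m$. With (\ref{diff}), this gives
\begin{equation}\label{sup}
\En(u)=\sup_{r>0}\,mI_u(r)/r^2.
\end{equation}

We call $u$ \emph{harmonic} if it minimizes energy among equivariant Sobolev maps to $Y$. In that case, for every $p\in Y$,
\begin{equation}\label{subharmonic}
\Delta\, d^2(p,u)\geq2\tr h
\end{equation}
in the sense of distributions; see \cite[Proposition 2.2]{GS} and \cite[\S2.4]{KS}. The following existence statement is standard.

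\begin{prop}\label{exist}
Suppose $\Gam$ acts without a fixed point on a complete CAT(0) space of dimension at most $k$. Then there is a nonconstant equivariant Lipschitz harmonic map from $\Hy^n$ to some complete CAT(0) $\Gam$-space of dimension at most $k$.
\end{prop}

\begin{proof}
Fix a finite generating set of $\Gam$, and let $\delta(y)$ be the largest displacement of $y$ by a generator. For each $i\geq1$ the given space has a point $y_i$ such that $\delta\geq\delta(y_i)/2$ on the ball of radius $i\delta(y_i)$ about $y_i$. Otherwise, repeatedly halving $\delta$ would give a Cauchy sequence converging to a fixed point. Multiply the metric by $2/\delta(y_i)$ and take an ultralimit based at $y_i$. The result is a complete CAT(0) $\Gam$-space of dimension at most $k$ on which $\delta\geq1$ everywhere.

Let $\En_0$ be the infimum of the energies of equivariant maps to all spaces with these properties. For each target there is a minimizing sequence of Lipschitz maps, whose Lipschitz constants are bounded in terms of $X$ and their energies \cite[Theorem 2.6.4]{KS}. So we can choose uniformly Lipschitz equivariant maps $u_i:\Hy^n\lra Y_i$ to such spaces with $\En(u_i)\to\En_0$.

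Their ultralimit $u$ is an equivariant Lipschitz map to a space of the same kind. The functions $d(u_i(x),u_i(x'))$ converge locally uniformly along the ultrafilter, so (\ref{sup}) gives $\En(u)\leq\En_0$. Thus $u$ is harmonic. It is nonconstant because $\delta\geq1$.
\end{proof}

\section{The proof of Theorem \ref{criterion}}\label{criterionproof}

Let $u$ be an equivariant Lipschitz harmonic map to a complete CAT(0) space. Write $\En=\En(u)$ and $A=h^{1/2}$, so that $\En=\int_X|A|^2$. Define a tensor-valued distribution on $X$ by
\begin{equation}
\Theta_h(a,b,c)=\tfrac12\big((\nabla_ah)(b,c)+(\nabla_bh)(a,c)-(\nabla_ch)(a,b)\big).
\end{equation}
If $h$ is a smooth metric with Levi-Civita connection $\nabla^h$, this is $h(\nabla^h_ab-\nabla_ab,c)$. Our Bochner inequality is the following.

\begin{prop}\label{bochner}
For every smooth section $T$ of $S^2T^*X\otimes TX$,
\begin{equation}\label{master}
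2\langle\Theta_h,T\rangle-\int_X|AT|^2\leq(m+2)\En.
\end{equation}
Here $\langle\Theta_h,T\rangle=\int_X\sum_{a,b}\Theta_h(e_a,e_b,T(e_a,e_b))$ for an orthonormal frame $(e_a)$, and $A$ acts on the values of $T$.
\end{prop}

\begin{proof}
We bound $I_u(r)$ from both sides, to fourth order in $r$.

For the lower bound, let $f_x(s)$ be the mean of $d^2(u(x),u(\cdot))$ on the sphere of radius $s$ about $x$. Testing (\ref{subharmonic}) against radial functions gives
\begin{equation}V'(s)f_x'(s)\geq2\int_{B(x,s)}\tr h\,d\mathrm{vol}\end{equation}
for almost every $s$. The average of the right side over $x\in X$ is $2V(s)\En$. By (\ref{volume}),
\begin{equation}\label{lower}
I_u(r)\geq\frac{2\En}{m}\log\cosh r=\frac{\En}{m}\Big(r^2-\frac{r^4}{6}\Big)+O(r^6).
\end{equation}

For the upper bound, put $t=\sum_aT(e_a,e_a)$, and for $(x,v)\in SX$ set
\begin{equation}w=T(v,v)-\frac{t}{m+2}\in T_xX.\end{equation}
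Let $\gamma_r(s)=\exp_x(rsv)$ for $0\leq s\leq1$, and extend $w$ along $\gamma_r$ by parallel transport. The path
\begin{equation}c_r(s)=\exp_{\gamma_r(s)}\big(\tfrac12r^2s(1-s)w\big)\end{equation}
has the same endpoints as $\gamma_r$. At $r=0$, the map $(x,v)\mapsto c_r(s)$ is the projection $SX\lra X$. It is therefore a submersion for all small $r$ and all $s$. So for almost every $(x,v)$, property (\ref{diff}) holds at $c_r(s)$ for almost every $s$, and consequently
\begin{equation}
I_u(r)\leq L_r(h):=\int_{SX}\int_0^1h(\dot c_r,\dot c_r)\,ds.
\end{equation}
We claim that
\begin{equation}\label{expansion}
L_r(h)=\frac{r^2}{m}\int_X\tr h-\frac{r^4}{12}\int_{SX}\big(2\Theta_h(v,v,w)-h(w,w)\big)+O(r^5).
\end{equation}

Integration along the fibers of the submersions shows that $L_r(h)=\int_X\langle h,\Phi_r\rangle$, where $\Phi_r$ is a smooth tensor, independent of $h$ and smooth in $r$. The claim is a statement about the Taylor coefficients of $\Phi_r$. These are determined by their pairings with smooth positive definite tensors, so it suffices to check (\ref{expansion}) when $h$ is a smooth metric.

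In normal coordinates at $x$ we have $c_r=\gamma_r+J$. Here $J$ vanishes at both ends and equals $\frac12r^2s(1-s)w+O(r^3)$ in $C^1$. The first variation of the $h$-energy of $\gamma_r$ in the direction $J$ is
\begin{equation}
-2\int_0^1h(\nabla^h_{\dot\gamma_r}\dot\gamma_r,J)\,ds=-\frac{r^4}{6}\Theta_h(v,v,w)+O(r^5).
\end{equation}
The terms of higher order in $J$ contribute
\begin{equation}\int_0^1h_x(\dot J,\dot J)\,ds+O(r^5)=\frac{r^4}{12}h(w,w)+O(r^5).\end{equation}
The average over $SX$ of the $h$-energy of $\gamma_r$ is exactly $(r^2/m)\int_X\tr h$, by invariance under the geodesic flow. This proves (\ref{expansion}).

On the unit sphere, $v_av_b$ has mean $\delta_{ab}/m$, and $v_av_bv_cv_d$ has mean $(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})/(m(m+2))$. With our choice of $w$, this gives
\begin{align}
\int_{SX}\Theta_h(v,v,w)&=\frac{2\langle\Theta_h,T\rangle}{m(m+2)},\\
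\int_{SX}h(w,w)&=\int_X\Big(\frac{2|AT|^2-|At|^2}{m(m+2)}+\frac{|At|^2}{(m+2)^2}\Big)\leq\frac{2\int_X|AT|^2}{m(m+2)}.
\end{align}
The terms of order $r^2$ in (\ref{lower}) and (\ref{expansion}) agree. Comparing the terms of order $r^4$ yields (\ref{master}).
\end{proof}

The next lemma is the infinitesimal form of an inequality of Araki and Yamagami \cite{AY}.

\begin{lem}\label{sqrt}
Let $Q$ be a bounded nonnegative symmetric endomorphism of a Euclidean vector bundle with metric connection over $X$, and put $S=Q^{1/2}$. Suppose that $\nabla_aQ=SB_a+B_a^*S$ weakly, where $B$ is an endomorphism-valued $1$-form in $L^2$. Then $S\in W^{1,2}$, and
\begin{equation}\int_X|\nabla S|^2\leq2\int_X|B|^2.\end{equation}
\end{lem}

\begin{proof}
We have $Q\in W^{1,2}$, so $S_\ep=(Q+\ep)^{1/2}\in W^{1,2}$ for $\ep>0$. At a given point, diagonalize $S$, with eigenvalues $\sig_i$. Differentiating $S_\ep^2=Q+\ep$ gives
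\begin{equation}
(\nabla_aS_\ep)_{ij}=\frac{\sig_i(B_a)_{ij}+\sig_j(B_a)_{ji}}{(\sig_i^2+\ep)^{1/2}+(\sig_j^2+\ep)^{1/2}}.
\end{equation}
By Cauchy--Schwarz, the square of this is at most $(B_a)_{ij}^2+(B_a)_{ji}^2$. Thus $|\nabla S_\ep|^2\leq2|B|^2$. Now let $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Take $u$ from Proposition \ref{exist}, so that $\En>0$. Applying (\ref{master}) to all real multiples of $T$ gives
\begin{equation}\langle\Theta_h,T\rangle^2\leq(m+2)\En\int_X|AT|^2.\end{equation}
By the Riesz representation theorem, there is an $L^2$ section $B$ of $S^2T^*X\otimes TX$ with
\begin{equation}\Theta_h(a,b,c)=\langle AB(a,b),c\rangle,\qquad\int_X|B|^2\leq(m+2)\En.\end{equation}
Since $(\nabla_ah)(b,c)=\Theta_h(a,b,c)+\Theta_h(a,c,b)$, we have $\nabla_ah=AB_a+B_a^*A$ with $B_a=B(a,\cdot)$. Lemma \ref{sqrt} now gives
\begin{equation}\int_X|\nabla A|^2\leq2(m+2)\En.\end{equation}

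Let $A_0$ be the trace-free part of $A$. By (\ref{rank}) we have $(\tr A)^2\leq k|A|^2$, and so $|A_0|^2\geq(1-k/m)|A|^2$. Therefore
\begin{equation}
\lam(X)\Big(1-\frac km\Big)\En\leq\lam(X)\int_X|A_0|^2\leq\int_X|\nabla A_0|^2\leq2(m+2)\En.
\end{equation}
Dividing by $\En$ and substituting $m=2n$ finishes the proof.
\end{proof}

\section{The proofs of Theorems \ref{main} and \ref{noncong}}\label{mainproof}

A nontempered irreducible representation of $\U(n,1)$ is the Langlands quotient of a principal series $I(\sig,s)$ with $\real s>0$. Here $\sig$ is an irreducible representation of $M=\U(1)\times\U(n-1)$, and $s$ is normalized so that the trivial representation has $s=n$. The factor $\C^\times$ of the Levi subgroup acts in the inducing representation with absolute value $|z\bar z|^{\real s/2}$.

\begin{prop}\label{exponents}
Let $\pi$ be an automorphic representation of $G$ on which $\SU(n,1)$ acts nontrivially. Then $\pi_{v_0}$ is tempered, or it is the Langlands quotient of some $I(\sig,s)$ with $0<\real s<\beta$.
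\end{prop}

\begin{proof}
Let $G^*$ be the quasi-split inner form of $G$. Let $f=\bigotimes f_v$ be a test function on $G(\A)$, with transfer $f^*$ to $G^*$. We use two results.

First, the stable trace formula \cite{Ar1} expresses the trace of $f$ on $L^2(G(F)\backslash G(\A))$ as $S^{G^*}_{\mathrm{disc}}(f^*)$ plus terms from the endoscopic groups $\U(a)\times\U(n+1-a)$, $0<a<n+1$. Second, the stable multiplicity formula \cite[Theorem 5.1.2]{Mo} has the form
\begin{equation}\label{stable}
S^{G^*}_{\mathrm{disc}}(f^*)=\sum_\psi c_\psi\prod_vf_v^*(\psi_v).
\end{equation}
Here $\psi=\boxplus_i\,\mu_i\boxtimes\nu_{b_i}$, where $\mu_i$ is a unitary cuspidal representation of $\GL(a_i;\A_E)$, $\nu_b$ is the $b$-dimensional irreducible representation of $\mathrm{SL}(2)$, and $\sum a_ib_i=n+1$. Both identities can be separated according to infinitesimal characters and Satake parameters, and the latter determine $\psi$.

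Because $D$ has an involution of the second kind, it ramifies only over places $v$ of $F$ that split in $E$. Because it is a division algebra, its local indices $d_v$ have least common multiple $n+1$. So for each $0<a<n+1$ there is a split place $v$ with $d_v\nmid a$. No regular semisimple element of $\GL(a;F_v)\times\GL(n+1-a;F_v)$ comes from $G(F_v)$.

It follows that the transfer of $f_v$ to the corresponding endoscopic group vanishes. Also, $f_v^*$ has trace zero on every representation induced from this Levi subgroup. Thus all the endoscopic terms vanish, and so do the terms of (\ref{stable}) in which $\psi$ has more than one summand.

By linear independence of characters, $\pi$ therefore belongs to a parameter $\psi=\mu\boxtimes\nu_b$ with $b\mid n+1$, and $\pi_{v_0}$ occurs in the virtual character $f_{v_0}\mapsto f_{v_0}^*(\psi_{v_0})$. If $b=n+1$, then $\pi_v$ is one-dimensional at almost every split place. Strong approximation then makes $\SU(n,1)$ act trivially on $\pi$. Hence $b\leq\beta$.

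By the Jacquet--Shalika bound, the local component of $\mu$ above $v_0$ has exponents of absolute value less than $1/2$. So the characters of $\C^\times$ in the Langlands parameter attached to $\psi_{v_0}$ have absolute values $|z\bar z|^t$ with
\begin{equation}|t|<\frac{b-1}{2}+\frac12=\frac b2.\end{equation}
The stable character $f_{v_0}^*(\psi_{v_0})$ is a finite linear combination of stable standard characters whose exponents are dominated by these; see \cite[\S2.2]{Ar2} and \cite[\S8.2]{Mo}. By \cite{Sh} and parabolic induction, each of them transfers to $\U(n,1)$ either as zero or, up to sign, as a sum of standard characters with the same exponents. Each such standard representation is tempered or is an $I(\sig,s)$ with $0<\real s<b$. Passing to irreducible constituents does not increase $\real s$, and the proposition follows.
\end{proof}

\begin{prop}\label{gap}
Let $\rho$ be a representation of $\U(n)$ without nonzero invariant vectors. On sections of the associated bundle over $X_K$, we have $\nabla^*\nabla\geq n^2-\beta^2$.
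\end{prop}

\begin{proof}
We may take $\rho$ complex and irreducible. Each eigenvalue has the form $C_{\U(n)}(\rho)-C(\pi_{v_0})$. Here $\pi$ is automorphic, $\pi_{v_0}$ is a representation of $\PU(n,1)$ containing $\rho^*$, and the Casimir eigenvalues are computed with the invariant form that defines the metric. Since $\rho$ is nontrivial, Proposition \ref{exponents} applies.

If $\pi_{v_0}$ is tempered, the eigenvalue lies in the $L^2$ spectrum of $\nabla^*\nabla$ on $\Hy^n$. By Kato's inequality it is at least $n^2$.

Otherwise $C(\pi_{v_0})=s^2-n^2+C_M(\sig)$. By Frobenius reciprocity $\sig$ occurs in $\rho^*|_M$, so $C_M(\sig)\leq C_{\U(n)}(\rho)$. The eigenvalue is then at least $n^2-\real(s^2)\geq n^2-\beta^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat $\Gam_K$. Every $\U(n)$-invariant symmetric form on $\R^{2n}$ is a multiple of the metric. So Proposition \ref{gap} gives $\lam(X_K)\geq n^2-\beta^2$, and Theorem \ref{criterion} gives the first assertion. Since $\beta\leq(n+1)/2$,
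\begin{equation}\label{defect}
\frac{8n(n+1)}{n^2-\beta^2}\leq\frac{32n(n+1)}{(n-1)(3n+1)}.
\end{equation}
The right side is less than $14$ for $n\geq7$, and for $n<7$ the condition $\dim Y\leq2n-14$ is empty. If $n+1$ is prime, the left side is $8n/(n-1)$, which is less than $9$ for $n\geq10$.
\end{proof}

To reach noncongruence covers, we push tensor powers of a section down to $X_K$.

\begin{prop}\label{covers}
There is an absolute constant $c_0>0$ with the following property. If $X'\lra X_K$ is a cover of degree at most $N$, where $N\leq e^{c_0n}/8$, and $j=\lceil\log_2(4N)\rceil$, then
\begin{equation}\lam(X')\geq\frac{n^2-\beta^2}{4j}.\end{equation}
\end{prop}

\begin{proof}
Let $W$ denote the space of trace-free symmetric forms on $\R^{2n}$, and also the associated bundle. For unit vectors $z,z'\in W$, the function $g\mapsto\langle z,gz'\rangle$ on $\U(n)$ has mean zero and is $2$-Lipschitz for the Hilbert--Schmidt metric. By concentration of measure \cite[Theorem 5.17]{Me}, its absolute value exceeds $1/2$ with probability at most $2e^{-c_0n}$, for an absolute $c_0>0$. Hence
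\begin{equation}\label{moment}
\int_{\U(n)}|\langle z,gz'\rangle|^j\,dg\leq2^{-j}+2e^{-c_0n}\leq\frac1{2N}.
\end{equation}

A smooth section of $W$ over $X'$ is given locally on $X_K$ by its branches $z_1,\dots,z_\ell$, with $\ell\leq N$. Put $t_i=z_i^{\otimes j}/|z_i|^{j-1}$, extended by zero where $z_i=0$. These sections are Lipschitz, with $|t_i|=|z_i|$ and $|\nabla t_i|^2\leq j|\nabla z_i|^2$. Let $T:\R^\ell\lra W^{\otimes j}$ have columns $t_i$. Then $S=(TT^*)^{1/2}$ does not depend on the ordering of the branches, so it is a section of $\End(W^{\otimes j})$ over $X_K$.

Write the polar decomposition as $T=SU$. Then $U$ is a contraction and $S=TU^*=UT^*$. Lemma \ref{sqrt} applies to $Q=TT^*$ with $B_a=U(\nabla_aT)^*$, and we obtain
\begin{equation}\label{push}
|S|^2=\sum_i|z_i|^2,\qquad\int_{X_K}|\nabla S|^2\leq2j\int_{X_K}\sum_i|\nabla z_i|^2.
\end{equation}

Let $\bar S$ be the pointwise projection of $S$ to the $\U(n)$-invariant endomorphisms. For $g\in\U(n)$,
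\begin{equation}
\langle S,gSg^{-1}\rangle=\tr\big((T^*gT)(U^*g^{-1}U)\big)\leq\sum_{i,l}|\langle t_i,gt_l\rangle|.
\end{equation}
Averaging over $g$ and using (\ref{moment}), we find
\begin{equation}|\bar S|^2\leq\frac1{2N}\Big(\sum_i|z_i|\Big)^2\leq\frac12|S|^2.\end{equation}
The projection is parallel, so Proposition \ref{gap} applied to $S-\bar S$ gives
\begin{equation}\int_{X_K}|\nabla S|^2\geq\frac{n^2-\beta^2}{2}\int_{X_K}|S|^2.\end{equation}
Together with (\ref{push}), this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noncong}]
Choose $\Gam_K<\Gam$. It suffices to treat $\Lambda\cap\Gam_K$, which has index at most $N$ in $\Gam_K$.

Suppose first that $N\leq e^{c_0n}/8$. The right side of (\ref{defect}) is less than $28$ for all $n\geq2$. So Proposition \ref{covers} and Theorem \ref{criterion} give a fixed point in all dimensions up to $2n-112\lceil\log_2(4N)\rceil$. This is at least $2n-C\log(2N)$ for a suitable absolute $C$.

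If instead $N>e^{c_0n}/8$, then $3\log(2N)>c_0n$. In this case the statement is empty once $C\geq6/c_0$.
\end{proof}

\section{The proof of Theorem \ref{trees}}\label{treeproof}

We begin with $n=2$ and $X=X_K$, where we need two facts. The first is the theorem of Blasius and Rogawski that $X$ has Picard number one \cite[Theorem 3]{BR}.

The second concerns the primitive part $P$ of $H^2(S_K,\Q)$. By Matsushima's formula, $P_\C=\bigoplus\pi_f^K\otimes P(\pi_f)$, where the $\pi_f^K$ are pairwise nonisomorphic irreducible Hecke modules. Only the three cohomological discrete series of $\PU(2,1)$ contribute. Each has one-dimensional cohomology, and the three types are $(2,0)$, $(1,1)$ and $(0,2)$. Automorphic representations of $G$ have multiplicity one \cite[\S14.6]{Ro}, so every Hodge number of $P(\pi_f)$ is at most one.

\begin{lem}\label{dihedral}
If $n=2$, then $H^1(X,\Q_\chi)=0$ for every character $\chi:\Gam_K\lra\{\pm1\}$.
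\end{lem}

\begin{proof}
Suppose not, and let $H$ be a simple summand of the polarizable Hodge structure $H^1(X,\Q_\chi)$. Let $P_X\subset P$ be the primitive cohomology of $X$. Cup product followed by projection is a morphism of Hodge structures $\phi:\bigwedge^2H\lra P_X$. If $0\neq\theta\in H^{1,0}$, the class of $i\theta\wedge\bar\theta$ is nonzero and has square zero. It is therefore not a multiple of the K\"ahler class, and so
\begin{equation}\label{nonzero}
\phi(\theta\wedge\bar\theta)\neq0.
\end{equation}

Let $\mf m$ be the Lie algebra of the Hodge group of $H\oplus P$. It is reductive. It is also the smallest algebraic Lie algebra over $\Q$ whose complexification contains the operator $\xi$ acting by $p-q$ in type $(p,q)$. Since $X$ has Picard number one, $\mf m$ has no invariants in $P_X$. Since $\mf m$ commutes with the Hecke operators, $\xi$ has simple eigenvalues on each irreducible submodule of $P_\C$. In particular, such a submodule has dimension at most three.

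Choose an irreducible submodule $W\subset H_\C$ containing a nonzero holomorphic form. The polarization identifies $\bar W$ with $W^*$. By (\ref{nonzero}), $W\otimes W^*$ and $(P_X)_\C$ have a common irreducible constituent $R$. It is nontrivial, it has dimension at most three, and the center of the Hodge group acts trivially on it. So $R$ is the adjoint representation of an ideal $\mf s\cong\mf{sl}_2$ of $\mf m_\C$, and $\mf s$ acts nontrivially on $W$. For each $\alpha\in\mathrm{Aut}(\C)$, the conjugate $R^\alpha$ also occurs in $P_\C$. Hence $\xi$ has a nonzero component in $\mf s^\alpha$.

Write $W^\alpha$ as a tensor product of irreducible modules over the simple ideals and the center of $\mf m_\C$. The only possible eigenvalues of $\xi$ on $W^\alpha$ are $\pm1$. This forces the $\mf s^\alpha$-factor to have dimension two, and every other component of $\xi$ to act on $W^\alpha$ by zero. In particular, the other conjugates of $\mf s$ act trivially on $W^\alpha$.

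Since $H$ is simple, the $W^\alpha$ span $H_\C$. So $\xi$ lies in the sum of $\sum_\alpha\mf s^\alpha$ and the kernel of the action on $H_\C$. Both ideals are defined over $\Q$, and by minimality their sum is $\mf m_\C$. It follows that $W$ is the standard representation of $\mf s$, with the complementary ideal acting trivially.

Now $\bar W\cong W^*\cong W$, so $\mf s$ and the $W$-isotypic part of $H_\C$ are defined over $\R$. The Weil operator induces a Cartan involution. It is nontrivial on $\mf s$, because $\mathrm{ad}\,\xi$ has the eigenvalues $\pm2$ there. So the real form of $\mf s$ is $\mf{sl}_2(\R)$, whose standard representation is real.

We may therefore replace $W$ by an isomorphic submodule defined over $\R$. For $0\neq\theta\in W^{1,0}$, the vector $\theta\wedge\bar\theta$ spans $\bigwedge^2W$ and is invariant. Its image under $\phi$ must vanish, which contradicts (\ref{nonzero}).
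\end{proof}

\begin{rem}
The lemma shows that $\Gam_K$ has no infinite dihedral quotient, which is \cite[Proposition 4.6]{St}. The proof in the arXiv version of \cite{St} needs the kernel of such a quotient to be closed in the congruence topology, and we were unable to justify that step. The argument above does not use it.
\end{rem}

\begin{proof}[Proof of Theorem \ref{trees}]
For $n\geq6$ and $\beta=1$, the right side of (\ref{bound}) exceeds one. So let $n$ be $2$ or $4$, and suppose that $\Gam_K$ acts on a complete $\R$-tree without a fixed point.

Proposition \ref{exist} gives a nonconstant harmonic map $u$ to a complete $\R$-tree. We apply the regularity and pluriharmonicity theorems of Gromov and Schoen \cite[\S\S6--7]{GS}, extended to $\R$-trees by Sun \cite{Su}. Off a closed set of Hausdorff codimension at least two, $u$ is locally a real pluriharmonic function, defined up to sign and an additive constant. The bounded holomorphic tensor $(\partial u)^2$ extends across this set. We obtain a nonzero $q\in H^0(X_K,S^2\Omega^1)$ of rank at most one at every point.

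For $n=4$, this contradicts Klingler's theorem \cite{Kli} that $H^0(X_K,S^i\Omega^1)=0$ for $1\leq i\leq n-1$ when $n+1$ is prime.

For $n=2$, the tensor $q$ is a section of $L^2$ for a saturated line subsheaf $L\subset\Omega^1$. If this section had a zero, $L$ would be ample, since the Picard number is one. But a line subsheaf of $\Omega^1$ has Iitaka dimension at most one \cite{Bo}. So $L^2$ is trivial, and $L$ is the flat bundle of a character $\chi:\Gam_K\lra\{\pm1\}$. The inclusion $L\subset\Omega^1$ then gives a nonzero class in $H^1(X_K,\C_\chi)$, contrary to Lemma \ref{dihedral}.
\end{proof}

\end{document}
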